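# Uniform integrability of quasi-plurisubharmonic functions under a Ricci lower bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the exponential integrability of $\omega$-plurisubharmonic functions on a compact Kähler manifold is controlled by the dimension, a lower bound on the Ricci curvature, and the diameter. No lower bound on the volume, no polarization and no ambient family is needed. The same holds for singular Kähler–Einstein metrics on projective klt varieties. Under a Ricci lower bound, bounded diameter is therefore equivalent to a uniform $L^\infty$ estimate for the complex Monge–Ampère equation. We also prove a version on geodesic balls that does not involve the diameter. Applications concern collapsing Calabi–Yau metrics, plurigenera, and constant scalar curvature metrics.

## Introduction

Let $(X,\omega)$ be a compact Kähler manifold of dimension $n$. Set $V=\int_X\omega^n$ and $\mu=\omega^n/V$. By results of Skoda and Tian [Sk72, Ti87], there are $\alpha,A>0$ such that

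$$
\int_X e^{-\alpha(u-\sup_X u)}\,d\mu\le A\qquad\text{for all }u\in \mathrm{PSH}(X,\omega).\tag{H1}
$$

Di Nezza, Guedj and Guenancia [DGG23, Thm. A] showed that Kołodziej's $L^\infty$ estimate [Ko98] depends on $(X,\omega)$ only through $n,\alpha,A$. The study of Kähler–Einstein metrics in families thus rests on making (H1) uniform. They do this for the fibres of a given proper map, with constants that depend on its total space.

Here we ask which intrinsic geometric quantities control (H1). The answer involves only the Ricci curvature and the diameter, even under collapse.

### The uniform estimate

**Theorem A.** *Let $K\ge0$, and let $(X,\omega)$ be one of the following, of dimension $n$ and diameter $D$:*

- *(a) a compact Kähler manifold with $\mathrm{Ric}(\omega)\ge-K\omega$;*
- *(b) a normal projective variety with klt singularities, with a singular Kähler–Einstein metric of Einstein constant at least $-K$, whose class is a positive multiple of an ample class.*

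*Then every $u\in\mathrm{PSH}(X,\omega)$ satisfies*

$$
\int_X e^{-\alpha(u-\sup_X u)}\,d\mu\le 2,\qquad \alpha=\frac{c}{D^{2}}\,e^{-C D\sqrt K},
$$

*where $c,C>0$ depend only on $n$.*

The Ricci bound cannot be dropped, as conics degenerating to two lines show [DGG23, Ex. 3.5]. The form of $\alpha$ is optimal up to the values of $c$ and $C$, by Theorem C and Remark 4.1.

### The diameter as a pluripotential quantity

The uniform estimate has a converse.

**Theorem B.** *Fix $p>1$. For any collection of compact Kähler $n$-folds with $\mathrm{Ric}(\omega)\ge-\omega$, the following are equivalent.*

1. *The diameters are bounded.*
2. *(H1) holds with uniform constants.*
3. *There is a uniform $M$ such that $\operatorname{osc}_X\varphi\le M$ whenever $(\omega+dd^c\varphi)^n=f\omega^n$ with $\|f\|_{L^p(\mu)}\le2$.*

When the Ricci curvature is nonnegative, the comparison is two-sided. Let $\alpha(\omega)$ be the largest exponent for which (H1) holds with $A=2$, and set

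$$
W=\sup\Big\{\int_X|u-u'|\,d\mu\ ;\ u,u'\in \mathrm{PSH}(X,\omega),\ \int_X u\,d\mu=\int_X u'\,d\mu=0\Big\}.
$$

This is the diameter of the set of closed positive currents in $\{\omega\}$, measured on potentials. On a Calabi–Yau manifold, all Ricci-flat metrics have the same measure $\mu$. The same definition then gives a number $W(\gamma)$ for every nef class $\gamma$.

**Theorem C.** *If $\mathrm{Ric}(\omega)\ge0$, then $D^2$, $W$ and $1/\alpha(\omega)$ are comparable, with constants depending only on $n$.*

*In particular, let $c_1(X)=0$, let $\gamma$ be nef, let $\omega_0$ be Kähler, and let $\omega_t\in\gamma+t\{\omega_0\}$ be Ricci-flat. Then*

$$
c\,W(\gamma)\le\liminf_{t\to0}\operatorname{diam}(X,\omega_t)^2\le\limsup_{t\to0}\operatorname{diam}(X,\omega_t)^2\le C\,W(\gamma).
$$

*Hence $(X,\omega_t)$ collapses to a point if and only if $\gamma$ contains a unique closed positive current.*

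For K3 surfaces, the last assertion is due to Fu and Ouyang [FO26].

### Removing the diameter

For a ball $B$, let $u_B$ denote the mean of $u$ on $B$.

**Theorem D.** *Let $(X,\omega)$ be a compact Kähler manifold and $r>0$, with $\mathrm{Ric}(\omega)\ge-r^{-2}\omega$. Let $u$ be a quasi-psh function with $dd^cu\ge-r^{-2}\omega$. Assume that $|u-u_B|_B\le1$ for every ball $B$ of radius $r$. Then, for every such ball,*

$$
\frac1{\operatorname{vol}B}\int_B e^{-c(u-u_B)}\le C,
$$

*where $c,C>0$ depend only on $n$. In particular all Lelong numbers of $u$ are at most $2n/c$.*

This applies with the same constants to all Kähler–Einstein metrics on canonically polarized $n$-folds, however degenerate they are.

### Almost nonnegative Ricci curvature

**Theorem E.** *There is $\varepsilon=\varepsilon(n)>0$ with the following properties. Let $(X,\omega)$ be a compact Kähler manifold with $\mathrm{Ric}(\omega)\ge-K\omega$ and $0\le KD^2\le1$.*

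1. *Let $L$ be a Hermitian line bundle with curvature at most $a\omega$, $a>0$. Every nonzero section of $L$ has log canonical threshold at least $\varepsilon/(aD^2)$, and multiplicity at most $naD^2/\varepsilon$ at every point.*
2. *If $H^0(X,mK_X)\ne0$ and $mKD^2\le\varepsilon$, then $mK_X$ is trivial.*
3. *Let $\bar S=nV^{-1}\int_X\mathrm{Ric}(\omega)\wedge\omega^{n-1}$. If $(nK+\max(\bar S,0))D^2<\varepsilon$, then $\{\omega\}$ contains a Kähler metric of constant scalar curvature.*

So a manifold with $\kappa(X)\ge0$ that carries Kähler metrics with $KD^2\to0$ has torsion canonical bundle. For surfaces one can take $m=12$, which gives a universal gap.

### Earlier work and method

Uniform versions of (H1) were known in three kinds of situation:

- in a given family: [DGG23] for Kähler families, and Y. Li [Li24] for polarized Calabi–Yau degenerations over a disc;
- under a positive Ricci lower bound, through Moser–Trudinger inequalities and Berndtsson's convexity theorem [Be15];
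- for non-collapsed polarized manifolds, through the partial $C^0$ estimate [DS14, LS22].

For $p>n$, the implication (1)⇒(3) of Theorem B follows from Yau's Moser iteration [Ya78]. The passage from pluripotential estimates to diameter bounds is due to Fu–Guo–Song [FGS20], and to Guo–Phong–Song–Sturm [GPSS24] without curvature assumptions. Our proof of (3)⇒(1) follows [FGS20]. To our knowledge, Theorems A and D are new even for Ricci-flat metrics.

The proofs twist the Aubin–Yau equation by a small multiple of $u$. The solution is a Kähler metric with Ricci curvature bounded below, and it is close to $\omega$ in $L^1$. If $u$ were too singular, this metric would grow a long thin end of very small volume. The Bishop–Gromov inequality forbids this.

Twisted equations of this kind appear in [DPS93] and in the Ricci iteration [Ru08]. Bounding a diameter by comparison with a set of large volume goes back to [DPS93, To09]. Case (b) of Theorem A uses the recent preprint [GSS26]; all other results use only published theorems.

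Our functions are globally defined. We do not know whether Theorem D holds for a function defined only on one ball.

## 1. Preliminaries

### 1.1. Notation

We write $dd^c=i\partial\bar\partial$, $\Delta=\operatorname{tr}_\omega dd^c$ and $\omega_\varphi=\omega+dd^c\varphi$. The distance and balls of $\omega_\varphi$ are denoted by $d_\varphi$ and $B_\varphi$. A $1$-Lipschitz function $f$ satisfies $df\wedge d^cf\le\omega$.

Constants $c,C$ depend only on $n$ and may change from line to line. On a compact Kähler manifold, every $\omega$-psh function is a decreasing limit of smooth ones [BK07].

### 1.2. Comparison geometry

Given $\kappa\ge1$, the letter $\Lambda$ denotes constants of the form $Ce^{C\sqrt\kappa}$.

**Lemma 1.1.** *Let $M$ be a closed Riemannian manifold of real dimension $2n$, with $\mathrm{Ric}\ge-\kappa$ and normalized volume $m$.*

*(i) For $t\ge3$, one has $m(B(p,t+2))\le\Lambda\, m(B(p,t-2))$.*

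*If moreover $\operatorname{diam}M\le10$, then:*

*(ii) if $\Delta f\ge-n$, then $\int(\sup f-f)\,dm\le\Lambda$;*

*(iii) if $|\nabla f|\le1+h$ with $h\ge0$, then*

$$
\iint\big(|f(x)-f(y)|-d(x,y)\big)_+\,dm\,dm\le\Lambda\int h\,dm .
$$

*Proof.* Item (i) is the Bishop–Gromov inequality. Item (iii) is the segment inequality [CC96, Thm. 2.11].

For (ii), put $g=\sup f-f\ge0$ and $r=\kappa^{-1/2}$. Moser's weak Harnack inequality [SC02] gives

$$
g_{B(y,2r)}\le C\Big(\inf_{B(y,r)}g+r^2\Big).
$$

Start from a maximum point of $f$ and chain this inequality along geodesics. At most $10\sqrt\kappa+1$ steps reach any ball, so $g_{B(y,r)}\le\Lambda$ for all $y$. Sum over a covering with bounded overlap. ∎

**Lemma 1.2.** *Let $M$ be as above with $\kappa=2$. Let $E$ be a measurable set with $m(E\cap B)\le\delta\,m(B)$ for every unit ball $B$. Then, for $0<\tau\le1$ and every Lipschitz function $h\ge0$,*

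$$
\int_Eh\,dm\le C\tau\int|\nabla h|\,dm+C\tau^{-2n}\delta\int h\,dm .
$$

*Proof.* By Bishop–Gromov, $E$ has density at most $C\tau^{-2n}\delta$ in every ball $B$ of radius $\tau$. Buser's inequality [Bu82] states that $\int_B|h-h_B|\le C\tau\int_B|\nabla h|$. Therefore

$$
\int_{E\cap B}h\le C\tau\int_B|\nabla h|+C\tau^{-2n}\delta\int_Bh .
$$

Sum over a covering with bounded overlap. ∎

We also use the cut-off functions of [CC96, Thm. 6.33]. If $\mathrm{Ric}\ge-1$ and $r\in\{\frac12,1\}$, there is a smooth $\chi$ with $0\le\chi\le1$, equal to $1$ on $B(y,r)$, supported in $B(y,2r)$, and such that $|\nabla\chi|+|\Delta\chi|\le C$.

### 1.3. Singular metrics

In case (b), write $\omega=\theta+dd^c\varphi_0$, where $\theta$ is a multiple of a Fubini–Study form and $\varphi_0$ is bounded. The Einstein equation reads

$$
\omega^n=e^{-\rho\varphi_0}\mu_X,
$$

where $\rho\ge-K$ and $\mu_X$ is an adapted measure with Ricci form $\rho\theta$.

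A function $u$ is $\omega$-psh if $\varphi_0+u$ is $\theta$-psh. Suprema and diameters are taken on $X_{\rm reg}$. By [CGZ13, Cor. C], every $\theta$-psh function is a decreasing limit of smooth functions $w_j$ such that $\theta+dd^cw_j$ is Kähler.

**Theorem 1.3** (Guo–Song–Sturm [GSS26, Thm. 1.1, Cor. 1.2]; see also [FS26, Lem. 3.1]). *Let $X$ be a projective klt variety. Let $\omega'$ be a positive current with bounded potentials in a Kähler class, which is a smooth Kähler met/ric on $X_{\rm reg}$. Assume that either $\omega'$ is Kähler–Einstein with constant at least $-\kappa$, or $\mathrm{Ric}(\omega')=-\kappa\omega'+\chi$ for a smooth Kähler form $\chi$. Then the completion of $(X_{\rm reg},\omega')$, with the measure $\omega'^n$, is a compact $\mathrm{RCD}(-\kappa,2n)$ space.*

Lemma 1.1 remains valid for these metrics, for bounded functions $f$ on $X_{\rm reg}$ that are smooth in (ii), and locally Lipschitz with $h\in L^2$ in (iii).

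Indeed, the singular set has zero capacity [Sz24, §2.1]. So these functions belong to $W^{1,2}$, and in (ii) they are weak subsolutions on the completion. Items (i) and (ii) use only Bishop–Gromov and the local Poincaré inequality, which hold on RCD spaces [St06, Ra12].

For (iii), consider the measure on geodesics that joins $m$-almost every pair of points. By the measure contraction property, its marginal at every time is at most $\Lambda m$. It is thus a test plan, and (iii) follows from the definition of the weak gradient.

## 2. The global estimate

We prove Theorem A. After rescaling, we may assume $D=1$. Set $\kappa=K+1$, and let $0<\beta\le1/(2\kappa)$ be a parameter to be chosen later.

Fix $u\in\mathrm{PSH}(X,\omega)$ with $\sup u=0$. Applying Lemma 1.1(ii) to approximants of $u$ gives

$$
\int_X(-u)\,d\mu\le\Lambda.\tag{2.1}
$$

### 2.1. An auxiliary metric

We choose bounded functions $v$ decreasing to $\beta u$, and solve

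$$
\omega_\varphi^n=e^{\kappa(\varphi-v)}\omega^n.\tag{2.2}
$$

The Ricci form of the solution is

$$
\mathrm{Ric}(\omega_\varphi)=-\kappa\omega_\varphi+\big[\mathrm{Ric}(\omega)+\kappa\omega+\kappa\,dd^cv\big].
$$

In case (a), take $v=\beta u_j$ with $u_j$ smooth and $\omega$-psh. Equation (2.2) has a smooth solution by the Aubin–Yau theorem [Ya78]. The bracket is at least $(1-\kappa\beta)\omega\ge0$.

In case (b), put $s=\kappa/(\kappa+\rho)\le\kappa$. The function $\varphi_0+s\beta u$ is $\theta$-psh. Approximate it by $w_j$ as in §1.3, and set $v=(w_j-\varphi_0)/s$. In terms of $\psi=\varphi_0+\varphi$, equation (2.2) becomes

$$
(\theta+dd^c\psi)^n=e^{\kappa\psi-(\kappa+\rho)w_j}\mu_X .
$$

It has a bounded solution, smooth on $X_{\rm reg}$ [EGZ09]. The bracket is the smooth Kähler form $(\kappa+\rho)(\theta+dd^cw_j)$, so Theorem 1.3 applies.

In both cases, Lemma 1.1 is available for $\omega$ and for $\omega_\varphi$. We write $\nu=\omega_\varphi^n/V$, and we take $j$ so large that $\int(v-\beta u)\,d\mu\le\beta$.

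**Lemma 2.1.** *One has $\varphi\ge\beta u-2n\beta/\kappa$. If $\ell_1,\dots,\ell_n$ are the eigenvalues of $\omega_\varphi$ with respect to $\omega$, then*

$$
\delta:=\int_X\log\frac{d\mu}{d\nu}\,d\mu=\int_X\sum_i(\ell_i-1-\log\ell_i)\,d\mu\le(\kappa+2n)\beta .
$$

*Proof.* Let $u_M=\max(u,-M)$, with $M$ so large that $\beta u_M\le v$. Set $\psi=\beta u_M+\frac n\kappa\log(1-\beta)$. Then

$$
\omega_\psi^n\ge(1-\beta)^n\omega^n\ge e^{\kappa(\psi-v)}\omega^n .
$$

The comparison principle [GZ17, Prop. 10.6] gives $\varphi\ge\psi$, which proves the first claim. It follows that $\delta=\kappa\int(v-\varphi)\,d\mu\le(\kappa+2n)\beta$.

The two expressions for $\delta$ agree because $\omega$ and $\omega_\varphi$ are cohomologous, so that $\int\sum_i\ell_i\,d\mu=n$. ∎

### 2.2. Bounding its diameter

**Lemma 2.2.** *There is a constant $\Lambda_0$, of the form $Ce^{C\sqrt\kappa}$, such that $\beta\le1/\Lambda_0$ implies $\delta\le1/16$ and $\operatorname{diam}(X,\omega_\varphi)\le10$.*

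*Proof.* Put $h=(\max_i\sqrt{\ell_i}-1)_+$. The elementary inequality $(\sqrt\ell-1)^2\le\ell-1-\log\ell$ gives $\int h\,d\mu\le\sqrt\delta$. Pinsker's inequality gives

$$
|\mu(E)-\nu(E)|\le\sqrt\delta\qquad\text{for every measurable set }E.\tag{2.3}
$$

Fix $p\in X_{\rm reg}$ and let $f=d_\varphi(p,\cdot)$. Then $|\nabla f|_\omega\le1+h$. Apply Lemma 1.1(iii) to $\omega$, whose diameter is $1$. We obtain a point $x_0$ such that $t=f(x_0)$ satisfies

$$
\int(|f-t|-1)_+\,d\mu\le\Lambda\sqrt\delta .
$$

Together with (2.3), this yields

$$
\nu\{|f-t|\ge2\}\le\eta:=(\Lambda+1)\sqrt\delta .
$$

Suppose that $t\ge3$. Lemma 1.1(i), applied to $\omega_\varphi$, gives

$$
1-\eta\le\nu(B_\varphi(p,t+2))\le\Lambda\,\nu(B_\varphi(p,t-2))\le\Lambda\eta .
$$

By Lemma 2.1, we can choose $\Lambda_0$ so that this is impossible and $\eta\le1/4$.

Hence $t<3$, and $\nu(B_\varphi(p,5))>1/2$. This holds for every $p$, so any two balls of radius $5$ meet. ∎

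### 2.3. Proof of Theorem A

Fix $\beta=\min(1/\Lambda_0,1/(2\kappa))$. We have

$$
\Delta_{\omega_\varphi}(-\varphi)=\operatorname{tr}_{\omega_\varphi}\omega-n\ge-n .
$$

Lemmas 2.2 and 1.1(ii) therefore give $\int(\varphi-\inf\varphi)\,d\nu\le\Lambda$.

The set $\{\varphi\le\inf\varphi+8\Lambda\}$ has $\nu$-measure at least $7/8$. By (2.3), its $\mu$-measure is at least $5/8$. By (2.1), the set $\{u\ge-2\Lambda\}$ has $\mu$-measure at least $1/2$.

These two sets meet. Evaluating the first inequality of Lemma 2.1 at a common point gives $\inf\varphi\ge-\Lambda_1$, with $\Lambda_1\ge1$ again of the form $Ce^{C\sqrt\kappa}$. Equation (2.2) now yields

$$
\int_Xe^{-\kappa v}\,d\mu=\int_Xe^{-\kappa\varphi}\,d\nu\le e^{\kappa\Lambda_1}.
$$

Letting $v$ decrease to $\beta u$, we get $\int e^{-\kappa\beta u}\,d\mu\le e^{\kappa\Lambda_1}$. By Jensen's inequality,

$$
\int_X e^{-\alpha u}\,d\mu\le2\qquad\text{for }\alpha=\beta\log2/\Lambda_1 .
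$$

Undoing the rescaling gives the stated exponent. ∎

## 3. The local estimate

We now prove Theorem D. After rescaling, we may assume $r=1$.

The total volume is no longer useful. We compare $\omega^n$ and $\omega_\varphi^n$ against weights that are adapted to both metrics, and we close the argument by a continuity method.

### 3.1. Set-up

The means of $u$ on unit balls with centres at distance at most $2$ differ by at most $C$. This follows by chaining and volume doubling. Glue these means with a partition of unity built from the cut-off functions of §1.2. We obtain a smooth function $\tilde u$ with

$$
|\nabla\tilde u|+|\Delta\tilde u|\le C,\qquad|\tilde u-u_B|\le C\ \text{ on each unit ball }B .
$$

By approximation, we may assume that $u$ is smooth, with $|u-\tilde u|_B\le C$ on all unit balls. Since $\Delta(u-\tilde u)\ge-C$, the mean value inequality gives $u\le\tilde u+C$.

For $0\le\beta\le1/2$, let $\varphi$ solve

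$$
\omega_\varphi^n=e^{2(\varphi-\beta u)}\omega^n.\tag{3.1}
$$

The solution depends smoothly on $\beta$ and vanishes for $\beta=0$. As in §2.1, we have $\mathrm{Ric}(\omega_\varphi)\ge-2\omega_\varphi$.

Evaluating (3.1) at a minimum of $\varphi-\beta u$ gives

$$
\omega_\varphi^n\ge(1-\beta)^n\omega^n,\qquad\varphi\ge\beta u-n\beta.\tag{3.2}
$$

On the other hand,

$$
\Delta\varphi=\sum_i(\ell_i-1)\ge\sum_i\log\ell_i=2(\varphi-\beta u).
$$

At a maximum of $\varphi-\beta\tilde u$, this gives $\varphi-\beta\tilde u\le C\beta$.

We can therefore fix $C_1=C_1(n)$ such that the function

$$
f:=\beta\tilde u-\varphi+C_1\beta
$$

satisfies

$$
f\ge\beta,\qquad f_B\le C\beta\quad\text{for every unit ball }B\text{ of }\omega.\tag{3.3}
$$

Introduce the mixed volume forms

$$
\Omega_j=\omega^j\wedge\omega_\varphi^{n-j},\qquad0\le j\le n .
$$

By (3.2) and Maclaurin's inequality,

$$
\sigma_j:=\Omega_j-(1-n\beta)\Omega_n\ge0.\tag{3.4}
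$$

Using Bishop–Gromov, fix $a=a(n)$ such that $\int e^{-a\,d(p,\cdot)}\le C\operatorname{vol}B(p,1)$ for each of the two metrics $\omega$ and $\omega_\varphi$. Call a positive Lipschitz function $g$ a *weight* if

$$
dg\wedge d^cg\le a^2g^2(\omega+\omega_\varphi).
$$

Both $e^{-a\,d(y,\cdot)}$ and $e^{-a\,d_\varphi(p,\cdot)}$ are weights.

From now on, $\lambda$ is a large constant and $0<\beta\le\lambda^{-2}$. The constants $C$ do not depend on $\lambda$ or $\beta$.

### 3.2. Two weighted inequalities

For $0\le j<n$, put

$$
\langle h,k\rangle_j=dh\wedge d^ck\wedge\omega^j\wedge\omega_\varphi^{n-1-j},\qquad N_j=\Omega_j+\Omega_{j+1}.
$$

The pairing is symmetric and nonnegative. We have $\langle g,g\rangle_j\le a^2g^2N_j$ for a weight $g$, and $\langle\tilde u,\tilde u\rangle_j\le CN_j$. For any Lipschitz $h$, Stokes' formula gives

$$
\int h\,(\Omega_j-\Omega_{j+1})=\int\langle h,f\rangle_j-\beta\int\langle h,\tilde u\rangle_j.\tag{3.5}
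$$

**Lemma 3.1.** *Let $g$ be a weight. Set $m_j=\int ge^{\lambda f}\Omega_j$ and $e_j=\int ge^{\lambda f}\langle f,f\rangle_j$. If $\lambda\ge\lambda_0(n)$, then*

$$
m_{j+1}+\lambda e_j\le3m_j .
$$

*Proof.* Take $h=ge^{\lambda f}$ in (3.5). The Cauchy–Schwarz inequality and $\lambda\beta\le1$ give

$$
m_j-m_{j+1}\ge\lambda e_j-Ce_j^{1/2}(m_j+m_{j+1})^{1/2}-C\beta(m_j+m_{j+1}).
$$

For large $\lambda$, the right-hand side is at least $\frac\lambda2e_j-\frac12(m_j+m_{j+1})$. ∎

**Lemma 3.2.** *For every weight $g$,*

$$
\Big|\int g\,(\Omega_j-\Omega_{j+1})\Big|\le C\int g\,(f^{1/2}+f^{3/2})\,N_j .
$$

*Proof.* Let $I=\int g(f^{1/2}+f^{3/2})N_j$ and $E=\int gf^{-1/2}\langle f,f\rangle_j$. Taking $h=gf^{1/2}$ in (3.5), we find

$$
\begin{aligned}
\tfrac12E={}&\int gf^{1/2}(\Omega_j-\Omega_{j+1})-\int f^{1/2}\langle g,f\rangle_j\\
&+\tfrac\beta2\int gf^{-1/2}\langle f,\tilde u\rangle_j+\beta\int f^{1/2}\langle g,\tilde u\rangle_j .
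\end{aligned}
$$

Since $f\ge\beta$, we have $\beta^2f^{-1/2}\le f^{3/2}$. The right-hand side is thus at most $CI+C(EI)^{1/2}$, so $E\le CI$.

Now take $h=g$ in (3.5). The first term on the right is bounded in absolute value by $a(EI)^{1/2}$. The second is bounded by $C\beta\int gN_j\le CI$. ∎

### 3.3. The set where $f$ is large

Put $S=\{f>1/\lambda\}$.

**Lemma 3.3.** *There is $\epsilon=\epsilon(n)>0$ with the following property. If a weight $g$ satisfies $\int ge^{\lambda f}\Omega_0\le7\int g\,\Omega_0$, then*

$$
\int g\,\sigma_0+\int_Sg\,\Omega_0\le\delta\int g\,\Omega_0,\qquad\delta:=C\big(\beta^{1/(4n+2)}+e^{-\lambda\epsilon/2}\big).
$$

*Proof.* Normalize $\int g\,\Omega_0=1$. By Lemma 3.1, $\int ge^{\lambda f}\Omega_j\le C$ for all $j$. In particular

$$
\int|\nabla g|_\omega\,\Omega_n\le C\int g\,N_{n-1}\le C .
$$

By (3.3), the set $\{f>\sqrt\beta\}$ has density at most $C\sqrt\beta$ in the unit balls of $\omega$. Apply Lemma 1.2 to $\omega$, with $\tau=\beta^{1/(4n+2)}$. This gives

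$$
\int_{\{f>\sqrt\beta\}}g\,\Omega_n\le C\tau,\qquad\text{hence}\qquad\int g\min(f,1)^{1/2}\,\Omega_n\le C\tau.\tag{3.6}
$$

Let $x_j=\int g\,\sigma_j\ge0$. We split the right-hand side of Lemma 3.2 according to the size of $f$, with $0<\epsilon\le1$.

- On $\{f\le\epsilon\}$, use $f^{1/2}+f^{3/2}\le2f^{1/2}$ and $N_j\le\sigma_j+\sigma_{j+1}+2\Omega_n$.
- On $\{f>\epsilon\}$, use $f^{1/2}+f^{3/2}\le Ce^{-\lambda\epsilon/2}e^{\lambda f}$.

We obtain

$$
x_j-x_{j+1}\le C\sqrt\epsilon\,(x_j+x_{j+1})+C\tau+Ce^{-\lambda\epsilon/2}.
$$

Fix $\epsilon$ so that the first coefficient is at most $1/2$. Since $x_n\le C\beta$, downward induction gives

$$
x_0\le C(\tau+e^{-\lambda\epsilon/2}).
$$

Finally, $\Omega_0\le\sigma_0+\Omega_n$ and $S\subset\{f>\sqrt\beta\}$. So (3.6) gives the bound on $\int_Sg\,\Omega_0$. ∎

**Lemma 3.4.** *There is $c_0=c_0(n)>0$ with the following property. Suppose that $S$ has $\Omega_0$-density at most $c_0\lambda^{-n}$ in every unit ball of $\omega_\varphi$. Then every weight $g$ satisfies*

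$$
\int ge^{\lambda f}\Omega_0\le6\int g\,\Omega_0 .
$$

*Proof.* Let $h=ge^{\lambda f}$. By Cauchy–Schwarz and Lemma 3.1,

$$
\int|\nabla h|_{\omega_\varphi}\Omega_0\le C(m_0+m_1)+C\lambda(e_0m_0)^{1/2}\le C\sqrt\lambda\,m_0 .
$$

Apply Lemma 1.2 to $\omega_\varphi$, with $\tau=c/\sqrt\lambda$. Choosing first $c$ and then $c_0$ small gives $\int_Sh\,\Omega_0\le m_0/2$.

Outside $S$ we have $h\le e\,g$. Hence $m_0\le2e\int g\,\Omega_0$. ∎

### 3.4. Proof of Theorem D

Let $g_p=e^{-a\,d_\varphi(p,\cdot)}$, and define

$$
Q(\beta)=\sup_{p\in X}\frac{\int g_pe^{\lambda f}\Omega_0}{\int g_p\,\Omega_0}.
$$

This is a continuous function of $\beta$, and $Q(0)=1$.

Suppose that $Q(\beta)\le7$. Lemma 3.3 applies to every $g_p$. By the choice of $a$, the set $S$ then has density at most $C\delta$ in every unit ball of $\omega_\varphi$.

Since $e^{-\lambda\epsilon/2}$ decays faster than $\lambda^{-n}$, we can fix $\lambda=\lambda(n)$, and then $\beta_0=\beta_0(n)$, so that

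$$
C\delta\le c_0\lambda^{-n}\quad\text{and}\quad\delta\le1/2\qquad\text{for all }\beta\le\beta_0 .
$$

Lemma 3.4 now gives $Q(\beta)\le6$. By continuity, $Q\le6$ on $[0,\beta_0]$. In particular the hypothesis of Lemma 3.4 holds for $\beta=\beta_0$.

Take $\beta=\beta_0$ and $g=e^{-a\,d(y,\cdot)}$. Lemma 3.4 shows that Lemma 3.3 applies to $g$. Therefore

$$
\int g\,\Omega_0\le\tfrac12\int g\,\Omega_0+\int g\,\Omega_n .
$$

It follows that

$$
\int ge^{\lambda f}\Omega_0\le12\int g\,\omega^n\le C\operatorname{vol}B(y,1).
$$

By (3.1),

$$
e^{-2\beta(u-\tilde u)}\omega^n=e^{2(\beta\tilde u-\varphi)}\Omega_0\le e^{\lambda f}\Omega_0 .
$$

This proves the integral estimate with $c=2\beta_0$. The bound on Lelong numbers follows from the local integrability of $e^{-cu}$. ∎

## 4. The diameter as a pluripotential quantity

### 4.1. Proof of Theorem B

The implication (1)⇒(2) is Theorem A. The implication (2)⇒(3) is [DGG23, Thm. A], applied with reference measure $\mu$.

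Assume (3), and let $B=B(y,2)$. Choose a smooth $\chi$ with $0\le\chi\le1$, $\chi=1$ on $B$, and $\int\chi\,d\mu\le2\mu(B)$. Set

$$
f=\frac{\chi}{2\|\chi\|_{L^p(\mu)}}+b,
$$

where the constant $b\in[\frac12,1]$ is chosen so that $\int f\,d\mu=1$. Then $\|f\|_{L^p(\mu)}\le2$. So the solution of $\omega_w^n=f\omega^n$ with $\sup w=0$ satisfies $w\ge-M$.

On $B$ we have

$$
n+\Delta w\ge nf^{1/n}\ge c\,\mu(B)^{-1/(np)} .
$$

Integrate against a cut-off function for $B(y,1)\subset B$ from §1.2. This gives

$$
c\,\mu(B)^{-1/(np)}\mu(B(y,1))\le C(1+M)\mu(B).
$$

By volume doubling, $\mu(B)\ge c(1+M)^{-np}$ for every $y$. Packing disjoint balls along a minimizing geodesic gives $D\le C(1+M)^{np}$. ∎

### 4.2. Proof of Theorem C

Let $u$ be $\omega$-psh with $\int u\,d\mu=0$. Jensen's inequality gives $\sup u\le\log2/\alpha(\omega)$, and we have $\int|u|\,d\mu\le2\sup u$. With Theorem A, this yields

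$$
W\le\frac{4\log2}{\alpha(\omega)}\le CD^2 .
$$

It remains to prove $W\ge cD^2$. Let $x,y$ be points at distance $D$. By Bishop–Gromov, the balls of radius $D/4$ around them have $\mu$-measure at least $4^{-2n}$. Smoothing and normalizing $d(x,\cdot)$, we obtain a smooth function $g$ with

$$
\int g\,d\mu=0,\qquad|g|\le\tfrac12,\qquad dg\wedge d^cg\le CD^{-2}\omega,\qquad\int g^2\,d\mu\ge c .
$$

Solve $\omega_w^n=(1+g)\omega^n$ with $\int w\,d\mu=0$. Put

$$
T=V^{-1}\sum_{j=0}^{n-1}\omega^j\wedge\omega_w^{n-1-j},
$$

so that $g\mu=dd^cw\wedge T$. Integrating by parts and using Cauchy–Schwarz, we get

$$
\Big(\int g^2d\mu\Big)^2\le\int dg\wedge d^cg\wedge T\cdot\int dw\wedge d^cw\wedge T\le\frac C{D^2}\int(-wg)\,d\mu .
$$

Hence $W\ge\int|w|\,d\mu\ge cD^2$.

For the second assertion, add $t\omega_0$ to the positive currents in $\gamma$. This shows $W(\gamma)\le W(\gamma+t\{\omega_0\})$. The $L^1$ compactness of normalized quasi-psh functions gives

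$$
\limsup_{t\to0}W(\gamma+t\{\omega_0\})\le W(\gamma).
$$

Finally, $W(\gamma)=0$ exactly when $\gamma$ contains a unique closed positive current. ∎

**Remark 4.1.** The exponential factor in Theorem A is necessary. Take a hyperbolic surface of genus two, and pinch a separating geodesic to length $l$ while the rest of the geometry stays bounded. Then $D=2\log(1/l)+O(1)$.

The solution of $\Delta u=1$ on one half and $\Delta u=-1$ on the other is $\omega$-psh. It has a fixed nonzero flux through a collar whose modulus is of order $1/l$. Hence $\sup u-\int u\,d\mu\ge c/l$, and $\alpha(\omega)\le Ce^{-D/2}$.

## 5. Almost nonnegative Ricci curvature

We prove Theorem E. By Theorem A, there is $\varepsilon=\varepsilon(n)$ such that (H1) holds with $A=2$ and $\alpha=\varepsilon/D^2$ whenever $KD^2\le1$.

**Multiplicities.** Let $s$ be a nonzero section of $L$. The function $a^{-1}\log|s|^2$ is $\omega$-psh, so $|s|^{-2\alpha/a}$ is integrable. This is the bound on the log canonical threshold. It also forces $(\alpha/a)\operatorname{mult}_xs<n$ at every point $x$. This proves (1).

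**Plurigenera.** The metric induced by $\omega$ on $mK_X$ has curvature $-m\,\mathrm{Ric}(\omega)\le mK\omega\le\alpha\omega$. Taking $a=\alpha$ above, we see that $|s|^{-2}$ is integrable for every nonzero section $s$ of $mK_X$. Such a section has no zero, so it trivializes $mK_X$. This proves (2).

**Constant scalar curvature.** Let $\varphi$ be a Kähler potential with $\sup\varphi=0$, and put $\nu=\omega_\varphi^n/V$. The Mabuchi functional is

$$
\begin{aligned}
\mathcal M(\varphi)={}&\int\log\frac{d\nu}{d\mu}\,d\nu+\frac{\bar S}{(n+1)V}\sum_{j=0}^n\int\varphi\,\omega^j\wedge\omega_\varphi^{n-j}\\
&-\frac1V\sum_{j=0}^{n-1}\int\varphi\,\mathrm{Ric}(\omega)\wedge\omega^j\wedge\omega_\varphi^{n-1-j}.
\end{aligned}
$$

Let $P=\int(-\varphi)\,d\nu$. Integration by parts shows that

$$
V^{-1}\int(-\varphi)\,\omega^j\wedge\omega_\varphi^{n-j}\le P\qquad\text{for all }j .
$$

By Jensen's inequality and (H1), the entropy term is at least $\alpha P-\log2$. Therefore

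$$
\mathcal M(\varphi)\ge\big(\alpha-\max(\bar S,0)-nK\big)P-\log2 .
$$

The coefficient of $P$ is positive by assumption, and $P$ dominates Aubin's functional $J(\varphi)$. So $\mathcal M$ is coercive. By the theorem of Chen and Cheng [CC21], coercivity of $\mathcal M$ implies that $\{\omega\}$ contains a metric of constant scalar curvature. This proves (3). ∎
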